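\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thme}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\def\sC{\mathscr{C}}
\def\sI{\mathscr{I}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\tM{\widetilde{M}}
\def\tal{\widetilde{\alpha}}
\def\tbe{\widetilde{\beta}}
\def\tga{\widetilde{\gamma}}
\def\tka{\widetilde{\kappa}}
\def\hal{\widehat{\alpha}}
\def\btr{\mathbf{1}}
\def\ovl{\overline}
\def\vep{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ind}{Ind}
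\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ONB}{ONB}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Actions of amenable C$^*$-tensor categories on injective factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the actions of an amenable rigid C$^*$-tensor category on the
injective factors of type II$_\infty$ and III up to cocycle conjugacy,
with no freeness assumption.
The invariant is the tensor category of intertwiners between the canonical
extensions, equipped with the dual flow, and we determine its range.
The main tool is a Rohlin theorem relative to the subcategory of centrally
trivial objects. It also holds on non-injective algebras and needs no
invariant state on the center.
As an application, we classify all injective subfactors of type III
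with finite index and amenable standard invariant.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the classification of actions of an amenable rigid
C$^*$-tensor category $\sC$ on von Neumann algebras.
We give a complete answer for the injective factors of type II$_\infty$
and III.
Categories are assumed to have at most countably many simple objects,
and the algebras on which they act have separable preduals.

An action of $\sC$ on a properly infinite von Neumann algebra $M$
is a unitary tensor functor $\alpha$ from $\sC$ to the endomorphisms of $M$.
A change of $\sC$ within its equivalence class makes such functors strict
(Section \ref{subsect:actions}), so cocycle actions are included.
Tomatsu proved the following uniqueness theorem \cite[Theorem 5.7]{To}.
Suppose that $\alpha$ and $\beta$ are centrally free,
that $\alpha_X$ and $\beta_X$ are approximately unitarily equivalent
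for every $X$,
and that $Z(M)$ has an invariant faithful normal state.
Then $\alpha$ and $\beta$ are strongly cocycle conjugate.
This extends results of Izumi \cite{Iz-near} and Masuda \cite{Ma-Rob},
which relied on Popa's classification of subfactors \cite{Po}.

Central freeness is a real restriction.
On a type III factor it excludes every action in which a non-trivial simple
object acts by a modular automorphism, or by a modular endomorphism in the
sense of \cite{Iz-can}.
For discrete amenable groups acting on injective factors, the general case
was settled by Ocneanu \cite{Oc} in the semifinite case and finally by
Katayama, Sutherland and Takesaki \cite{KST}; Masuda gave a proof that does
not depend on the type \cite{Ma-unif}.
There the centrally trivial elements form a normal subgroup, and one builds
Rohlin towers for the quotient group.
In a tensor category the centrally trivial objects form a subcategory
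$\sC_0$ that need not be normal.
Masuda and Tomatsu classified those actions of amenable discrete Kac algebras
whose modular part is normal, and noted that this leaves out many actions
even of finite dimensional Kac algebras \cite{MT-Kac}.
Nishihara's recent classification for groups with a compact open subgroup
\cite{Ni} again concerns centrally free actions.

We work with the cosets of $\sC_0$ in place of a quotient.
Call an action \emph{centrally free modulo} $\sC_0$ if it is free,
the objects of $\sC_0$ are centrally trivial, and all other simple objects
are properly centrally non-trivial.
Every free action on a factor is of this kind.
Our first result characterizes strong cocycle conjugacy for such actions
(Theorem \ref{thm:criterion}).

\begin{thme}\label{thme:criterion}
Let $\sC$ be amenable, and let $\alpha,\beta$ be actions on a properly
infinite von Neumann algebra $M$ that are centrally free modulo $\sC_0$.
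They are strongly cocycle conjugate if and only if there are unitaries
$u_X\in M^\omega$, $X\in\sC$, such that
\begin{itemize}
\item $u_X\alpha_X(\psi^\omega)u_X^*=\beta_X(\psi^\omega)$ and
$u_YT^\alpha=T^\beta u_X$ for all $\psi\in M_*$ and $T\in\sC(X,Y)$;
\item $u_N\in M$ for $N\in\sC_0$, and $u_{X\otimes Y}=u_X\alpha_X(u_Y)$
whenever $X$ or $Y$ belongs to $\sC_0$.
\end{itemize}
\end{thme}

For trivial $\sC_0$ this is Tomatsu's theorem with the invariant state
removed (Corollary \ref{cor:nostate}).

Now let $M$ be a factor with core $\tM$ and dual flow $\theta$, and let
$\tal_X$ be the canonical extension of $\alpha_X$.
The intertwiner spaces $(\tal_X,\tal_Y)\subset\tM$ form a W$^*$-tensor
category that contains $\sC$ and carries the flow $\theta$.
We denote it by $\Inv(\alpha)$.
The endomorphism algebra of its unit object is the flow of weights of $M$.
An abstract structure of this kind will be called a \emph{modular system}
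over $\sC$ (Definition \ref{defn:system}).
Here is our main result (Theorems \ref{thm:injective} and \ref{thm:model}).

\begin{thme}\label{thme:main}
Let $\sC$ be amenable.
Then $\alpha\mapsto\Inv(\alpha)$ induces a bijection from the cocycle
conjugacy classes of actions of $\sC$ on injective factors of type
II$_\infty$ or III onto the isomorphism classes of modular systems over
$\sC$.
Two actions on the same such factor $M$ are strongly cocycle conjugate if
and only if their invariants admit an isomorphism that is the identity on
$Z(\tM)$.
\end{thme}

The actions need not be free, and the endomorphisms $\alpha_X$ need not have
Connes--Takesaki modules.
For a discrete group, $\Inv(\alpha)$ encodes the invariants of \cite{KST}.
The theorem also applies to the representation category of any compact
metrizable group, with no condition on the modular part.

The classification theorems for subfactors in \cite[Theorem 5.1]{Po} and
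\cite[Theorem 7.2]{To} require the inclusion to be centrally free and
approximately inner.
See \cite{Loi,Wi} for classifications of further classes of type III
subfactors by means of the dual action, and \cite{Ex} for irreducible type
III$_1$ subfactors whose graphs change on passing to the core.
Theorem \ref{thme:main} removes both requirements for injective factors
(Theorem \ref{thm:subfactor}).

\begin{thme}\label{thme:subfactor}
An inclusion of injective factors of type II$_\infty$ or III with finite
index and amenable standard invariant is determined up to isomorphism by the
intertwiners between the powers of the canonical extension of its dual
canonical endomorphism, together with the dual flow and the Q-system.
\end{thme}

The proofs use several known ideas.
We state the Rohlin theorem as an approximately equivariant retraction from
an induced algebra; Barlak and Szab\'o viewed the Rohlin property of compact
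groups in a similar way \cite{BS}.
Our towers are a relative version of those in \cite{MT-min,To}, and we pile
them up by Ocneanu's method \cite{Oc}.
The use of cocycles that are trivial on the centrally trivial part, within
the intertwining argument of Evans and Kishimoto \cite{EK}, follows
\cite{Ma-unif}.
In the uniqueness proof, injectivity enters through the description of
approximately inner and centrally trivial endomorphisms in \cite{MT-app}.
The model actions adapt the construction of Hayashi and Yamagami \cite{HY};
compare also \cite{NY}.
We do not treat finite algebras, nor actions on non-factors in which a simple
object is centrally trivial on only a part of the center.

Section 2 fixes the notation.
Section 3 contains the Rohlin theorem, and Section 4 the proof of
Theorem \ref{thme:criterion}.
The completeness of the invariant is proved in Section 5, and its range is
determined in Section 6.
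Section 7 deals with subfactors.

\section{Notations and Terminology}

\subsection{Tensor categories and amenability}
We follow \cite[Chapter 2]{NT}.
The category $\sC$ is strict and rigid, has a simple unit $\btr$, and has
direct sums and subobjects.
We write $XY$ for $X\otimes Y$, and $X\prec Y$ if $\sC(X,Y)$ contains an
isometry.
For simple $X$, $\ONB(X,Y)$ is an orthonormal basis of $\sC(X,Y)$.
The standard solutions $R_X\in\sC(\btr,\ovl XX)$ and
$\ovl R_X=R_{\ovl X}$ are normalized to be isometries, so that
$(1_{\ovl X}\otimes\ovl R_X^*)(R_X\otimes1_{\ovl X})=d(X)^{-1}$.
The right partial trace of $a\colon YW\to Y'W$ is
\[
E_W(a):=(1_{Y'}\otimes\ovl R_W^*)(a\otimes1_{\ovl W})(1_Y\otimes\ovl R_W).
\]
We have $E_{WW'}=E_WE_{W'}$, and $\tr:=E_Y$ is the normalized categorical
trace on $\sC(Y,Y)$.

Let $\|X\|\le d(X)$ be the norm of the fusion matrix of $X$ on
$\ell^2(\Irr(\sC))$. It is subadditive in $X$, and
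\[
\|X\|^2=\lim_{n\to\infty}\big(\dim\sC(\btr,(X\ovl X)^{2n})\big)^{1/2n}.
\]
The category is \emph{amenable} if $\|X\|=d(X)$ for all $X$.
This is equivalent to the F\o lner condition used in \cite{To};
see \cite{HI} and \cite[Section 2.7]{NT}.

By a \emph{subcategory} $\sC_0$ we mean a full one that contains $\btr$ and
is closed under tensor products, conjugates, direct sums and subobjects.

\subsection{Actions}\label{subsect:actions}
Choose a countable set $\cS$ of objects that meets every isomorphism class.
Replace $\sC$ by the equivalent category whose objects are the finite words
in $\cS$, with concatenation as the tensor product.
A cocycle action $(\alpha,c)$ in the sense of \cite{To} becomes a strict
functor on this category: send $s_1\cdots s_n$ to
$\alpha_{s_1}\circ\cdots\circ\alpha_{s_n}$, and conjugate the morphisms by
the coherence unitaries built from $c$.
This passage respects cocycle conjugacy and strong cocycle conjugacy in both
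directions, and we assume from now on that it has been made.

Thus an \emph{action} on $M$ consists of unital normal endomorphisms
$\alpha_X$ with $\alpha_{XY}=\alpha_X\circ\alpha_Y$ and $\alpha_\btr=\id$,
and a $*$-functor $\sC(X,Y)\ni T\mapsto T^\alpha\in(\alpha_X,\alpha_Y)$ with
\[
(T\otimes1_Z)^\alpha=T^\alpha,\qquad(1_Z\otimes T)^\alpha=\alpha_Z(T^\alpha).
\]
We drop the superscript when only one action is present.
The left inverse of $\alpha_X$ is $\phi_X(x):=R_X^*\alpha_{\ovl X}(x)R_X$.
For $\psi\in M_*$ put $\alpha_X(\psi):=\psi\circ\phi_X$ and
$(a\psi b)(x):=\psi(bxa)$.
By \cite[Section 2.6]{To},
$\alpha_X(a\psi b)=\alpha_X(a)\alpha_X(\psi)\alpha_X(b)$,
$\alpha_X(\alpha_Y(\psi))=\alpha_{XY}(\psi)$, and
\begin{equation}\label{eq:Tpsi}
d(X)\,T\alpha_X(\psi)=d(Y)\,\alpha_Y(\psi)T\quad\text{for }T\in\sC(X,Y).
\end{equation}

Let $\cV:=U(M)^{\cS}$.
Given $\alpha$, we extend $v\in\cV$ to all words by
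$v_{XY}=v_X\alpha_X(v_Y)$.
The \emph{perturbation} $\alpha^v$ is given by $\Ad v_X\circ\alpha_X$ and
$T\mapsto v_YT^\alpha v_X^*$.
It satisfies $\alpha^v_X(\psi)=v_X\alpha_X(\psi)v_X^*$.
For an isomorphism $\vartheta$, the action $\vartheta\cdot\alpha$ is given by
$\vartheta\alpha_X\vartheta^{-1}$ and $T\mapsto\vartheta(T^\alpha)$.
Two actions are \emph{cocycle conjugate} if
$\beta=(\vartheta\cdot\alpha)^v$ for some $\vartheta$ and $v$, and
\emph{strongly cocycle conjugate} if $\vartheta$ can be taken in the group
$\ovl{\Int}(M)$ of approximately inner automorphisms.

\subsection{Ultraproduct von Neumann algebras}
Fix a free ultrafilter $\omega$.
Let $M^\omega$ be the Ocneanu ultraproduct, $M_\omega\subset M'\cap M^\omega$
the asymptotic centralizer, and $\tau\colon M^\omega\to M$ the expectation
given by the weak limit \cite{AH,Oc}.
We identify $\psi\in M_*$ with $\psi^\omega=\psi\circ\tau$.
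By \cite[Lemma 2.1]{To},
\begin{equation}\label{eq:ultra}
\|x\psi_1-\psi_2x\|=\lim_{n\to\omega}\|x_n\psi_1-\psi_2x_n\|
\quad\text{for }x=(x_n)^\omega.
\end{equation}
A bounded sequence for which this limit vanishes, for some faithful positive
$\psi_1$ and $\psi_2$, defines an element of $M^\omega$.
An action extends termwise to $M^\omega$.
The maps $\alpha_X$ and $\phi_X$ commute with $\tau$, and
$\phi_X(M_\omega)\subset M_\omega$.

We will use fast reindexation in the following form;
see \cite[Lemma 5.3]{Oc} and \cite[Lemma 3.10]{MT-min}.
Let $P,Q\subset M^\omega$ be countably generated von Neumann subalgebras,
with $M\subset P$ and $\alpha_X(P)\subset P$ for all $X$.
Then there is a $*$-homomorphism $\Psi\colon P\to M^\omega$ that fixes $M$,
commutes with every $\alpha_X$, maps $P\cap M_\omega$ into
$Q'\cap M_\omega$, and satisfies
\[
\tau(q\Psi(y))=\tau(q)\tau(y)\quad\text{for }q\in Q,\ y\in P.
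\]
We call $\Psi(y)$ a \emph{copy of $y$ independent of $Q$}.

\subsection{Central freeness modulo a subcategory}
An action is \emph{free} if $(\alpha_X,\alpha_Y)$ is spanned by
$\sC(X,Y)Z(M)$ for all $X$ and $Y$.
An endomorphism $\rho$ is \emph{centrally trivial} if $\rho=\id$ on
$M_\omega$.
It is \emph{properly centrally non-trivial} if no non-zero $a\in M$ satisfies
$ax=\rho(x)a$ for all $x\in M_\omega$.

\begin{defn}
An action $\alpha$ is \emph{centrally free modulo} a subcategory $\sC_0$
if it is free, $\alpha_N$ is centrally trivial for $N\in\sC_0$, and
$\alpha_X$ is properly centrally non-trivial for each simple $X\notin\sC_0$.
\end{defn}

This property is stable under perturbations.

\begin{lem}\label{lem:basic}
Let $\alpha$ be an action on $M$.
\begin{enumerate}
\item If $a,b\in M_\omega$ and $a\alpha_X(b)=0$, then
$\alpha_{\ovl X}(a)b=0$.
\item The objects $N$ with $\alpha_N$ centrally trivial form a subcategory
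$\sC_0$.
\item If $M$ is a factor and $\alpha$ is free, then $\alpha$ is centrally
free modulo this $\sC_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $y:=d(X)\alpha_{\ovl X}(\ovl R_X^*)$.
Then $yR_X=1$, and $y$ commutes with $M_\omega$ and
$\alpha_{\ovl X}(M_\omega)$.

(1). Applying $\alpha_{\ovl X}$ and multiplying by $R_X$ on the right gives
$\alpha_{\ovl X}(a)R_Xb=0$. Now multiply by $y$ on the left.

(2). Only conjugates need an argument.
If $\alpha_X$ is centrally trivial and $x\in M_\omega$, then
$\alpha_{\ovl X}(x)R_X=\alpha_{\ovl XX}(x)R_X=xR_X$.
Again multiply by $y$.

(3). Let $X$ be simple. The elements $a\in M$ with $(\alpha_X(x)-x)a=0$ for
all $x\in M_\omega$ form a right ideal $qM$ which is stable under left
multiplication by $\alpha_X(M)$. Hence $q\in\alpha_X(M)'\cap M=\C$.
\end{proof}

\section{Rohlin property}

In this section $\sC$ is amenable and $\alpha$ is centrally free modulo
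$\sC_0$.

\subsection{The induced algebra}
Let $Q\subset M^\omega$ be a countably generated von Neumann subalgebra that
contains $M$ and is mapped into itself by every $\alpha_X$.
Let $\Ind Q$ be the C$^*$-algebra of bounded families $x=(x_Z)_{Z\in\sC}$
in $Q$ such that
\begin{equation}\label{eq:ind}
x_{Z'}T=Tx_Z\quad(T\in\sC(Z,Z')),\qquad
x_{NZ}=\alpha_N(x_Z)\quad(N\in\sC_0).
\end{equation}
Define $j\colon Q\to\Ind Q$ and endomorphisms $\hal_Y$ of $\Ind Q$ by
\[
j(q)_Z:=\alpha_Z(q),\qquad\hal_Y(x)_Z:=x_{ZY}.
\]
For $T\in\sC(Y,Y')$ we have $\hal_{Y'}(x)j(T)=j(T)\hal_Y(x)$.

\begin{thm}\label{thm:Rohlin}
Let $F$ be a finite set of objects, $\varphi\in M_*$ a state and $\vep>0$.
There exist a unital $*$-homomorphism $\pi\colon\Ind Q\to M^\omega$ and a
projection $h\in M_\omega$ with the following properties.
\begin{enumerate}
\item[(R1)] $\pi\circ j=\id_Q$.
\item[(R2)] If $\psi_1,\psi_2\in M_*$ and
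$x_Z\alpha_Z(\psi_1)=\alpha_Z(\psi_2)x_Z$ for all $Z$, then
$\pi(x)\psi_1=\psi_2\pi(x)$.
\item[(R3)] The projection $h$ commutes with the range of $\pi$, and
$h\,\alpha_Y(\pi(x))=h\,\pi(\hal_Y(x))$ for all $Y\in F$ and $x\in\Ind Q$.
\item[(R4)] $\varphi(h)>1-\vep$.
\end{enumerate}
\end{thm}

If (R1) holds, then the equality in (R3) passes from an object to its
subobjects, because $h$ commutes with $M$.
So it suffices to treat $F=\{X\}$ with $X\cong\ovl X$ and $\btr\prec X$.

\subsection{F\o lner sets of cosets}
For $Z,Z'\in\Irr(\sC)$ write $Z\sim Z'$ if $Z'\prec NZ$ for some
$N\in\sC_0$, or equivalently if $Z\ovl{Z'}$ has a simple subobject in
$\sC_0$.
Let $\Gamma$ be the set of equivalence classes, and let $o=\Irr(\sC_0)$ be
the class of $\btr$.
For $K\subset\Gamma$, let $P_Y^K\in\sC(Y,Y)$ be the projection onto the
isotypic components whose classes lie in $K$.
It is natural in $Y$, and $P^K_{NY}=1_N\otimes P^K_Y$ for $N\in\sC_0$.
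The family $Z\mapsto E_X(P^K_{ZX})$ inherits these two properties.
Hence its value at a simple $Z$ is a scalar that depends only on the class
$c$ of $Z$. We denote it by
\[
p_X(c,K)=\tr(P^K_{ZX}).
\]
The $p_X$ are Markov kernels on $\Gamma$, and $p_{XY}=p_Xp_Y$.

For simple $Z$ and $V$, the number $\tr(P^o_{Z\ovl V})$ is non-zero exactly
when $Z\sim V$.
It depends only on the class of $Z$, and it is symmetric in $Z$ and $V$
because $\sC_0$ is closed under conjugates.
So it has a common value $m(c)^{-1}$ for all $Z,V\in c$.
By naturality,
\begin{equation}\label{eq:m}
E_{\ovl V}(P^o_{Z\ovl V})=m(c)^{-1}P_Z^c
\quad\text{for all }Z\in\sC,\ V\in c.
\end{equation}
We regard $m$ as a measure on $\Gamma$.
If $\sC_0$ is trivial, then $m(Z)=d(Z)^2$.

\begin{lem}\label{lem:Folner}
Let $X\cong\ovl X$, $\btr\prec X$ and $\delta>0$.
There is a non-empty finite set $K\subset\Gamma$ such that the finite sets
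\[
K^-:=\{c\mid p_X(c,K)=1\}\ \subset\ K\ \subset\
K^+:=\{c\mid p_X(c,K)>0\}
\]
satisfy $m(K^+)\le(1+\delta)m(K^-)$.
Moreover $p_X(c,K^+)=1$ for $c\in K$.
\end{lem}
\begin{proof}
Let $Z\in c$ and $V\in c'$.
By \eqref{eq:m}, $\tr(P^o_{ZX\ovl V})=m(c')^{-1}p_X(c,c')$.
The left side does not change when $ZX\ovl V$ is replaced by its conjugate.
Hence $m(c)p_X(c,c')=m(c')p_X(c',c)$, that is, $p_X$ is reversible.
This gives the last assertion and the finiteness of $K^+$ for finite $K$.
By amenability,
\[
p_X^{2n}(o,o)^{1/2n}=\tr(P^o_{X^{2n}})^{1/2n}
\ge d(X)^{-1}\big(\dim\sC(\btr,X^{2n})\big)^{1/2n}\longrightarrow1.
\]
A reversible Markov chain with spectral radius $1$ does not satisfy a strong
isoperimetric inequality \cite[Theorem 10.3]{Wo}.
So for each $\delta'>0$ there is a non-empty finite $K$ with
\[
\sum_{c\in K,\ c'\notin K}m(c)p_X(c,c')\le\delta'm(K).
\]
If $Y\prec ZX$ with $Y$ and $Z$ simple, then $d(Z)\le d(Y)d(X)$.
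Therefore every non-zero value of $p_X$ is at least $d(X)^{-2}$.
It follows that $m(K\setminus K^-)$ and $m(K^+\setminus K)$ are at most
$d(X)^2\delta'm(K)$. Take $\delta'$ small.
\end{proof}

\subsection{Wandering projections}
A projection $e\in M_\omega$ is \emph{wandering} for $W$ if
$e\alpha_W(e)=0$. Its subprojections are then wandering as well.

\begin{lem}\label{lem:wander}
Let $W\notin\sC_0$ be simple and $z\in Z(M)$ a non-zero projection.
There is a non-zero projection $e\le z$ in $M_\omega$ that is wandering
for $W$.
\end{lem}
\begin{proof}
Put $\rho:=\alpha_W$.
By freeness, $\rho$ restricts to an automorphism of $Z(M)$ with inverse
$\alpha_{\ovl W}$ \cite[Lemma 2.14]{To}.
If some central projection $p\le z$ has $\rho(p)\ne p$, then
$p(1-\rho(p))$ or $p(1-\rho^{-1}(p))$ has the required properties.
So assume that $\rho$, and hence $\phi_W$ and $\phi_{\ovl W}$, are the
identity on $Z(M)z$.

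The algebra generated by $M_\omega$ and $\rho(M_\omega)$ commutes with
$\rho(M)$ and with every $\rho(\psi)$, $\psi\in M_*$.
Thus $\tau$ restricts to a $Z(M)$-valued trace on it.
By proper central non-triviality, some projection $p\le z$ in $M_\omega$
has $\rho(p)\ne p$. Then
\[
2\big(\tau(p)-\tau(p\rho(p))\big)=\tau\big((p-\rho(p))^2\big)\neq0.
\]
After shrinking $z$ and cutting $p$ by it, we may assume that $\tau(p)$ is
invertible in $Z(M)z$ and that $\tau(p\rho(p))\le c\,\tau(p)$ for a constant
$c<1$.

Fix $n$. Let $q$ be the product of $n$ copies of $p$, each independent of the
preceding copies and of their images under $\rho$. Then
\[
\tau(q)=\tau(p)^n,\qquad\tau(q\rho(q))=\tau(p\rho(p))^n\le c^n\tau(q).
\]
Let $k:=q\vee s(\phi_W(q))\vee s(\phi_{\ovl W}(q))\in M_\omega z$,
where $s(\cdot)$ denotes the support.
For any action, any projection $q\in M_\omega$ and any normal state
$\varphi$, one has
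$\varphi(s(\phi_W(q)))\le2d(W)^2\varphi(\phi_W(q))$ by
\cite[Lemma 2.20]{To}. Hence
\[
\tau(q)\le\tau(k)\le D\tau(q),\qquad D:=1+4d(W)^2.
\]
We have $q\rho(1-k)=0$, because $\phi_W$ is faithful and annihilates
$\rho(1-k)q\rho(1-k)$.
Likewise $q\alpha_{\ovl W}(1-k)=0$, so $(1-k)\rho(q)=0$ by
Lemma \ref{lem:basic} (1).

Define projections by $g_0:=0$ and $g_i:=g_{i-1}(1-k_i)+q_i$, where
$(q_i,k_i)$ is a copy of $(q,k)$ independent of $g_{i-1}$ and
$\rho(g_{i-1})$.
The mixed terms in $g_i\rho(g_i)$ vanish, and therefore
\begin{align*}
\tau(g_i)&=\tau(g_{i-1})(1-\tau(k))+\tau(q),\\
\tau(g_i\rho(g_i))
&=\tau(g_{i-1}\rho(g_{i-1}))\,\tau\big((1-k)\rho(1-k)\big)+\tau(q\rho(q))\\
&\le\tau(g_{i-1}\rho(g_{i-1}))(1-\tau(k))+c^n\tau(q).
\end{align*}
By induction $\tau(g_i\rho(g_i))\le c^n\tau(g_i)\le c^n$.
Also $\tau(g_i)\to\tau(q)\tau(k)^{-1}\ge z/D$ in norm.
Thus for every $n$ there is a projection $g\le z$ in $M_\omega$ with
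$\tau(g)\ge z/(2D)$ and $\tau(g\rho(g))\le c^n$.

Fix a faithful normal state $\varphi$.
From a representing sequence of the $n$-th such projection, pick a projection
$e_n\le z$ in $M$, in such a way that $(e_n)$ is central,
$\varphi(e_n)\ge\varphi(z)/(3D)$, and $e_n\rho(e_n)\to0$ in the strong$*$
topology. Then $e:=(e_n)^\omega$ has the required properties.
\end{proof}

\begin{lem}\label{lem:cover}
Let $L\subset\Irr(\sC)\setminus\sC_0$ be finite, $\varphi'\in M_*$ a state
and $\delta>0$.
There are finitely many projections $e_r\in M_\omega$, wandering for all
$W\in L$, and scalars $\lambda_r>0$ such that
$b:=\sum_r\lambda_r\tau(e_r)$ satisfies $b\le1$ and $\varphi'(b)\ge1-\delta$.
\end{lem}
\begin{proof}
Let $z\ne0$ be a central projection.
Suppose that $0\ne e\le z$ is wandering for a part of $L$, and let $W\in L$.
Take $e'\neq0$ wandering for $W$ with $e'\le s(\tau(e))$, and multiply $e$ by
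a copy of $e'$ independent of $e$.
The product is non-zero, since $\tau$ maps it to $\tau(e)\tau(e')$.
Repeating this, we find $0\ne e\le z$ wandering for all of $L$.
Cut $e$ by a suitable spectral projection $z'\neq0$ of $\tau(e)$.
Then $(1-\delta/2)z'\le\lambda\tau(ez')\le z'$ for some $\lambda>0$.
A maximal orthogonal family of such $z'$ has sum $1$, and a large finite
subfamily does the job.
\end{proof}

\subsection{Construction of Rohlin towers}
Let $X$ and $K^-\subset K\subset K^+$ be as in Lemma \ref{lem:Folner}.
Choose $Z_c\in c$ for each $c\in K^+$.
Let $L$ be the set of simple objects outside $\sC_0$ that are contained in
some $Z_cX\ovl{Z_{c'}}$.

\begin{lem}\label{lem:tower}
Let $e\in Q'\cap M_\omega$ be wandering for all $W\in L$.
For $J\subset K^+$ and $x\in\Ind Q$ put
\[
\pi_J(x):=\sum_{c\in J}m(c)\phi_{Z_c}(e\,x_{Z_c}),\qquad
f_J:=\pi_J(1)\in M_\omega.
\]
\begin{enumerate}
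\item Each $\pi_J$ is a $*$-homomorphism satisfying {\rm(R2)}. Moreover
$\pi_J(j(q))=f_Jq$ and $\pi_J(x)\pi_{J'}(y)=\pi_{J\cap J'}(xy)$.
\item $f_{K^-}\alpha_X(\pi_K(x))=\pi_{K^-}(\hal_X(x))$.
\item $(1-f_{K^+})\alpha_X(f_K)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Z$ be one of the objects $Z_{c'}$ or $Z_{c'}X$ with $c'\in K^+$.
We claim that
\begin{equation}\label{eq:key}
e\,\alpha_Z(\pi_J(x))=e\,P_Z^J\,x_Z.
\end{equation}
Let $V:=Z_c$ and $P:=P^o_{Z\ovl V}$.
For a simple $W\prec Z\ovl V$, the product $e\alpha_W(e)$ equals $e$ if
$W\in\sC_0$ and $0$ otherwise.
As $e$ commutes with $M$, we get $e\alpha_{Z\ovl V}(e)=eP$.
For $N\in\sC_0$ and $T\in\sC(N,Z\ovl V)$, the relations \eqref{eq:ind} give
\[
T^*\alpha_{Z\ovl V}(x_V)=\alpha_N(x_V)T^*=x_{NV}T^*=T^*x_{Z\ovl VV}.
\]
Hence $P\alpha_{Z\ovl V}(x_V)=Px_{Z\ovl VV}$.
Using \eqref{eq:ind} once more and then \eqref{eq:m}, we obtain
\begin{align*}
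e\,\alpha_Z(\phi_V(e\,x_V))
&=\alpha_Z(R_V^*)\,e\,\alpha_{Z\ovl V}(e\,x_V)\,\alpha_Z(R_V)\\
&=e\,\alpha_Z(R_V^*)P\,x_{Z\ovl VV}\,\alpha_Z(R_V)\\
&=e\,E_{\ovl V}(P)\,x_Z=m(c)^{-1}e\,P_Z^c\,x_Z.
\end{align*}
Summing over $c\in J$ proves \eqref{eq:key}.

(1). Recall that $\phi_Z(a)b=\phi_Z(a\alpha_Z(b))$ and that $e$ commutes with
each $x_Z$.
This gives $\pi_J(j(q))=f_Jq$ and $\pi_J(x)^*=\pi_J(x^*)$.
Together with \eqref{eq:key} it also gives the product formula.
By \eqref{eq:Tpsi}, for $a\in M^\omega$ we have
\[
\phi_Z(a)\psi_1-\psi_2\phi_Z(a)
=d(Z)^2R_Z^*\,\alpha_{\ovl Z}
\big(a\alpha_Z(\psi_1)-\alpha_Z(\psi_2)a\big)R_Z.
\]
Since $e$ commutes with all of $M_*$, property (R2) follows.

(2). Suppose that $p_X(c,J')=1$ for all $c\in J$, that is,
$P^{J'}_{Z_cX}=1$. Then \eqref{eq:key} gives
\[
f_J\,\alpha_X(\pi_{J'}(x))
=\sum_{c\in J}m(c)\phi_{Z_c}\big(e\,\alpha_{Z_cX}(\pi_{J'}(x))\big)
=\pi_J(\hal_X(x)).
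\]
Take $(J,J')=(K^-,K)$.

(3). The same formula with $(J,J')=(K,K^+)$ and $x=1$ gives
$f_K\alpha_X(1-f_{K^+})=0$.
Now use Lemma \ref{lem:basic} (1) and $X\cong\ovl X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Rohlin}]
Let $F=\{X\}$ as above and $\delta:=\vep/3$.
Take $K$ from Lemma \ref{lem:Folner}.
Take $e_r$, $\lambda_r$ and $b$ from Lemma \ref{lem:cover}, for the set $L$
and the state
\[
\varphi':=m(K^-)^{-1}\sum_{c\in K^-}m(c)\,\varphi\circ\phi_{Z_c}.
\]
Call $(\pi,h)$ \emph{admissible} if it satisfies (R1)--(R3) and the range of
$\pi$ lies in a countably generated von Neumann algebra.
The pair given by $\pi(x)=x_\btr$ and $h=0$ is admissible.
We will show that an admissible pair with $\varphi(h)\le1-3\delta$ can be
replaced by one in which $\varphi(h)$ is larger by at least
$\delta m(K^-)/\sum_r\lambda_r$.
As this number is fixed, finitely many replacements will give (R4).

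Take copies of the $e_r$ independent of $h$ and of the range of $\pi$, which
contains $Q$.
Apply Lemma \ref{lem:tower} to the $r$-th copy, and write
$h_r\le f_r\le k_r$ for $f_{K^-}\le f_K\le f_{K^+}$.
These three projections are themselves copies, so they commute with $h$ and
with the range of $\pi$. Put
\[
\pi'(x):=(1-f_r)\pi(x)+\pi_K(x),\qquad h':=(1-k_r)h+h_r.
\]
Then $\pi'$ is a unital $*$-homomorphism satisfying (R1) and (R2).
Each of the two summands of $h'$ commutes with its range.
By Lemma \ref{lem:tower} (3),
\[
(1-k_r)h\,\alpha_X(\pi'(x))=(1-k_r)h\,\alpha_X(\pi(x))
=(1-k_r)h\,\pi'(\hal_X(x)).
\]
Lemma \ref{lem:tower} (2) gives $h_r\alpha_X(1-f_r)=0$, and then
\[
h_r\,\alpha_X(\pi'(x))=\pi_{K^-}(\hal_X(x))=h_r\,\pi'(\hal_X(x)).
\]
So $(\pi',h')$ is admissible for every $r$.

By independence,
$\varphi(h')-\varphi(h)=\varphi(h_r)-\varphi(\tau(h)\tau(k_r))$.
Here $\tau(h)\in Z(M)$, and
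$\sum_r\lambda_r\tau(k_r)=\sum_{c\in K^+}m(c)\phi_{Z_c}(b)\le m(K^+)$.
Therefore
\begin{align*}
\sum_r\lambda_r\big(\varphi(h_r)-\varphi(\tau(h)\tau(k_r))\big)
&\ge m(K^-)\varphi'(b)-m(K^+)\varphi(h)\\
&\ge m(K^-)\big(1-\delta-(1+\delta)(1-3\delta)\big)\\
&\ge\delta m(K^-).
\end{align*}
Some $r$ thus gives the desired increase.
\end{proof}

\section{Classification modulo the centrally trivial part}

An \emph{approximate equivalence} from $\alpha$ to $\beta$ is a family of
unitaries $u_X\in M^\omega$ such that
\[
u_X\alpha_X(\psi)=\beta_X(\psi)u_X,\qquad u_YT^\alpha=T^\beta u_X
\]
for all $\psi\in M_*$ and $T\in\sC(X,Y)$.
The first equality implies that $u_X\alpha_X(a)=\beta_X(a)u_X$ for $a\in M$.
We call $u$ \emph{$\sC_0$-bimodular} if $u_N\in M$ for $N\in\sC_0$, and
$u_{XY}=u_X\alpha_X(u_Y)$ whenever $X$ or $Y$ is in $\sC_0$.

\begin{thm}\label{thm:criterion}
Let $\sC$ be amenable, and let $\alpha,\beta$ be actions on $M$ that are
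centrally free modulo $\sC_0$.
They are strongly cocycle conjugate if and only if there is a
$\sC_0$-bimodular approximate equivalence from $\alpha$ to $\beta$.
\end{thm}

We topologize the set of actions on $M$ as follows: $\gamma^n\to\gamma$ if
$\gamma^n_X(\psi)\to\gamma_X(\psi)$ in norm and $T^{\gamma^n}\to T^\gamma$ in
the strong$*$ topology, for all $X$, $\psi$ and $T$.
This topology is metrizable.
The Polish group $\cG:=\cV\rtimes\ovl{\Int}(M)$ acts by
$(v,\vartheta)\cdot\gamma:=(\vartheta\cdot\gamma)^v$.
Its orbit maps are continuous, and its orbits are the strong cocycle
conjugacy classes.

A \emph{marked action} is a pair $(\gamma,\mu)$, where $\gamma$ is an action
that is centrally free modulo $\sC_0$ and $\mu=(\mu_N)_{N\in\sC_0}$ is a
family of unitaries in $M$.
Marked actions carry the product topology, and $\cV$ acts on them by
$v\cdot(\gamma,\mu):=(\gamma^v,(v_N\mu_N)_N)$.
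We say that $(\gamma,\mu)$ and $(\gamma',\mu')$ are \emph{linked} if there is
a $\sC_0$-bimodular approximate equivalence $u$ from $\gamma$ to $\gamma'$
with $u_N\mu_N=\mu_N'$ for all $N\in\sC_0$.

For such a $u$, the equality $u_X\gamma_X(a)=\gamma'_X(a)u_X$ holds as soon
as $a\in M$ or $X\in\sC_0$.
It follows that $(u_X^*)_X$ is a bimodular approximate equivalence from
$\gamma'$ to $\gamma$, and that $(v_Xu_X)_X$ is one from $\gamma$ to
$\gamma'^v$.
So being linked is symmetric, and it depends only on the two $\cV$-orbits.

\subsection{Approximation by perturbations}

\begin{lem}\label{lem:exist}
If $(\alpha,\mu)$ and $(\beta,\mu')$ are linked, then $(\beta,\mu')$ lies in
the closure of $\cV\cdot(\alpha,\mu)$.
\end{lem}
\begin{proof}
Let $u$ be the linking family, and let $Q$ contain all $u_X$.
Put
\[
y_X:=(u_Z^*u_{ZX})_{Z\in\sC}.
\]
This unitary belongs to $\Ind Q$, by the naturality of $u$ and the rule
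$u_{NZ}=u_N\alpha_N(u_Z)$.
For $T\in\sC(X,Y)$ and $N\in\sC_0$ one checks entrywise that
\[
y_X\hal_X(y_Y)=y_{XY},\qquad y_Yj(T^\alpha)=j(T^\beta)y_X,\qquad y_N=j(u_N),
\]
and that
$(y_X)_Z\,\alpha_Z(\alpha_X(\psi))=\alpha_Z(\beta_X(\psi))\,(y_X)_Z$.

Let $F$ be a finite set of words closed under taking initial segments.
Take $(\pi,h)$ from Theorem \ref{thm:Rohlin} for $F$, a faithful state
$\varphi$ and $\vep>0$.
The unitaries $V_X:=\pi(y_X)$ commute with $h$ and satisfy
\[
V_X\alpha_X(\psi)=\beta_X(\psi)V_X,\qquad V_YT^\alpha=T^\beta V_X,\qquad
V_N=u_N.
\]
Define $v_s:=V_s$ for $s\in\cS$, and extend by $v_{XY}=v_X\alpha_X(v_Y)$.
Then $v_X\alpha_X(\psi)=\beta_X(\psi)v_X$ for all $X$.
If $X\in F$ and $hv_X=hV_X$, then (R3) gives
\[
hv_{Xs}=V_Xh\,\alpha_X(\pi(y_s))=V_Xh\,\pi(\hal_X(y_s))=hV_{Xs}.
\]
By induction $hv_X=hV_X$ for all $X\in F$.
In particular $v_X$ commutes with $h$.
Thus, for $X,Y,N\in F$, the elements $v_YT^\alpha v_X^*-T^\beta$ and
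$v_N-u_N$ vanish when multiplied by $h$ on either side.
Recall that $\varphi(1-h)<\vep$.
Represent each $v_s$ by a sequence of unitaries $v_s^n\in M$, and use
\eqref{eq:ultra}.
For suitable $F$, $\vep$ and $n$, the marked action $v^n\cdot(\alpha,\mu)$
then lies in any prescribed neighborhood of $(\beta,\mu')$.
\end{proof}

\subsection{Approximate vanishing of the first cohomology}

\begin{lem}\label{lem:unique}
Let $(\gamma,\mu)$ be a marked action and $\mathcal U$ a neighborhood of the
identity in $\cG$.
If $v\in\cV$ and $v\cdot(\gamma,\mu)$ is close enough to $(\gamma,\mu)$, then
$\gamma^v\in\mathcal U\cdot\gamma$.
\end{lem}
\begin{proof}
Let $v^n\cdot(\gamma,\mu)\to(\gamma,\mu)$.
It suffices to find one $n$ with $\gamma^{v^n}\in\mathcal U\cdot\gamma$.
The unitaries $u_X:=(v_X^n)^\omega$ form an approximate equivalence from
$\gamma$ to itself.
They satisfy $u_{XY}=u_X\gamma_X(u_Y)$ for all $X,Y$, and $u_N=1$ for
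$N\in\sC_0$.
Let $Q$ contain them, and form $\Ind Q$ with respect to $\gamma$.
Then $y:=(u_Z)_Z$ belongs to $\Ind Q$, and $\widehat\gamma_X(y)=y\,j(u_X)$.

Take $(\pi,h)$ for a finite set $F\subset\cS$, a faithful state $\varphi$ and
$\vep>0$.
By (R2), $w:=\pi(y)$ is a unitary in $M_\omega$.
By (R1) and (R3), $h\gamma_s(w)=hwu_s$ for $s\in F$, and $h$ commutes with
$w$. Hence $u_s\gamma_s(w^*)wh=h$.

Represent $w$ by unitaries $w_n\in M$, and put
$b^n_s:=v_s^n\gamma_s(w_n^*)w_n$.
The action $\Ad w_n^*\cdot\gamma$ is the perturbation of $\gamma$ by
$(w_n^*\gamma_s(w_n))_s$. Therefore
\[
\gamma^{v^n}=(b^n,\Ad w_n^*)\cdot\gamma.
\]
Along $\omega$ we have $\Ad w_n^*\to\id$ and
$\lim\varphi(|b_s^n-1|^2)\le4\vep$ for $s\in F$.
So $(b^n,\Ad w_n^*)\in\mathcal U$ for suitable $F$, $\vep$ and $n$.
\end{proof}

\subsection{Intertwining argument}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
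Let $u$ be a bimodular approximate equivalence from $\alpha$ to $\beta$.
Then $\xi_{-1}:=(\alpha,(1)_N)$ and $\xi_0:=(\beta,(u_N)_N)$ are linked.
By Lemma \ref{lem:exist}, each of their $\cV$-orbits lies in the closure of
the other.
Fix a metric $\varrho$ on the marked actions that dominates a metric on the
underlying actions, and a complete metric $\partial$ on $\cG$.

We construct $\xi_n=(\gamma^n,\mu^n)\in\cV\cdot\xi_{n-2}$ and $g_n\in\cG$,
with $g_{-1}=g_0=1$, such that $\gamma^n=g_n\cdot\alpha$ for odd $n$ and
$\gamma^n=g_n\cdot\beta$ for even $n$.
Suppose that $\xi_n$ and $g_n$ are given, where $n\geq0$.
By Lemma \ref{lem:unique} we can choose $0<r_n<2^{-n}$, decreasing in $n$,
with the following property:
if $\varrho(v\cdot\xi_n,\xi_n)<2r_n$, then $(\gamma^n)^v=g\cdot\gamma^n$ for
some $g\in\cG$ with $\partial(gg_n,g_n)<2^{-n}$.
Next choose $\xi_{n+1}\in\cV\cdot\xi_{n-1}$ with
$\varrho(\xi_{n+1},\xi_n)<r_n$.
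For $n=0$, let $g_1\in\cV$ be the perturbation just used.
For $n\ge1$ we have $\varrho(\xi_{n+1},\xi_{n-1})<2r_{n-1}$, so we can take
$g_{n+1}$ with $\partial(g_{n+1},g_{n-1})<2^{-(n-1)}$.

The limits $g:=\lim_kg_{2k+1}$ and $g':=\lim_kg_{2k}$ exist in $\cG$, and
\[
g\cdot\alpha=\lim_k\gamma^{2k+1}=\lim_k\gamma^{2k}=g'\cdot\beta.
\]

Conversely, let $\beta=(\vartheta\cdot\alpha)^v$ with
$\vartheta=\lim_n\Ad w_n$.
We may assume that $v=1$.
Put $w:=(w_n)^\omega$ and $u_X:=w\alpha_X(w^*)$.
This is an approximate equivalence from $\alpha$ to $\beta$, and
$u_{XY}=u_X\alpha_X(u_Y)$ for all $X,Y$.
Let $N\in\sC_0$.
Any two subsequences of $(w_n)$ define unitaries $w',w''\in M^\omega$ with
$w'^*w''\in M_\omega$.
Since $\alpha_N$ fixes $w'^*w''$, we get
$w'\alpha_N(w'^*)=w''\alpha_N(w''^*)$.
Hence $(w_n\alpha_N(w_n^*))_n$ is a strong$*$ Cauchy sequence, and
$u_N\in M$.
\end{proof}

\begin{cor}\label{cor:nostate}
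Let $\alpha,\beta$ be centrally free actions of an amenable $\sC$ on a
properly infinite von Neumann algebra.
If $\alpha_X$ and $\beta_X$ are approximately unitarily equivalent for all
$X$, then $\alpha$ and $\beta$ are strongly cocycle conjugate.
\end{cor}
\begin{proof}
Centrally free actions are free \cite[Remark 2.17]{To}, so they are centrally
free modulo the subcategory $\sC_0$ of multiples of $\btr$.
For simple $Y$, take unitaries $u_Y\in M^\omega$ with
$u_Y\alpha_Y(\psi)=\beta_Y(\psi)u_Y$ for all $\psi$, and with $u_\btr=1$.
Put $u_X:=\sum_Y\sum_{T\in\ONB(Y,X)}T^\beta u_YT^{\alpha*}$.
This is an approximate equivalence.
Its bimodularity follows from naturality, applied to $T\otimes1_X$ and
$1_X\otimes T$ with $T\in\ONB(\btr,N)$.
\end{proof}

\section{Classification of actions on injective factors}

\subsection{Cores and canonical extensions}
We refer to \cite{FT} and \cite[Chapter XII]{Ta}.
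The core $\tM$ has a trace $\Tr$ and a flow $\theta$ with
$\Tr\circ\,\theta_t=e^{-t}\Tr$ and $\tM^\theta=M$.
It is generated by $M$ and the unitaries $h_\psi^{it}$, where $\psi\in M_*$
is faithful and positive and $\Tr(h_\psi\,\cdot\,)$ is the dual weight of
$\psi$.
Conversely, a von Neumann algebra with a faithful normal semifinite trace and
a flow that scales it in this way is canonically the core of its fixed point
algebra.

An action $\alpha$ has a \emph{canonical extension} $\tal$ to $\tM$
\cite{Iz-can}, \cite[Section 6.8]{To}.
It commutes with $\theta$, has the same morphisms $T^\alpha$, and satisfies
\[
\tal_X(h_\psi)=d(X)h_{\alpha_X(\psi)}.
\]
If $\sC$ is amenable and $M$ is a factor, then $d(\alpha_X)=d(X)$
\cite[Corollary 2.7.9]{NT}.
In that case $\tal_X$ is Izumi's canonical extension of the endomorphism
$\alpha_X$.
Izumi's extension is compatible with composition and with intertwiners
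\cite[Proposition 2.5]{Iz-can}, so that
$(\tal_X,\tal_Y)^\theta=(\alpha_X,\alpha_Y)$.

\begin{lem}\label{lem:trace}
Let $\gamma$ be an action on $\tM$ that commutes with $\theta$ and has all
$T^\gamma$ in $M$, and let $\alpha$ be its restriction to $M$.
Then $\gamma=\tal$ if and only if
$\Tr\circ\,\phi_X^\gamma=d(X)^{-1}\Tr$ for all $X$.
\end{lem}
\begin{proof}
The left inverse $\phi_X^\gamma$ commutes with $\theta$.
Hence $\Tr(h_\psi\phi_X^\gamma(\,\cdot\,))$ is the dual weight of
$\alpha_X(\psi)$, whose density is $h_{\alpha_X(\psi)}$.
So $\Tr\circ\,\phi^\gamma_X$ has the density
$h_{\alpha_X(\psi)}\gamma_X(h_\psi)^{-1}$.
\end{proof}

\begin{defn}\label{defn:system}
A \emph{modular system} over $\sC$ is a pair $(\sI,\theta)$ as follows.
\begin{enumerate}
\item[(M1)] $\sI$ is a strict W$^*$-tensor category with the same objects as
$\sC$, and it contains $\sC$ as a tensor $*$-subcategory.
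Its morphism spaces have separable preduals, and its tensor product is
separately normal. The unit object need not be simple.
\item[(M2)] $\theta$ is a pointwise $\sigma$-weakly continuous action of $\R$
on $\sI$ by strict tensor $*$-automorphisms.
It is the identity on $\sC$, and it is ergodic on $\sI(\btr,\btr)$.
\item[(M3)] For $a\in\sI(X,Y)$ and $b\in\sI(Y,X)$,
\[
d(X)R_X^*(1_{\ovl X}\otimes ba)R_X=d(Y)R_Y^*(1_{\ovl Y}\otimes ab)R_Y.
\]
\end{enumerate}
An \emph{isomorphism} of modular systems is a strict tensor $*$-isomorphism
that is the identity on $\sC$ and intertwines the flows.
\end{defn}

Let $\alpha$ be an action on a factor $M$.
Put $\sI^\alpha(X,Y):=(\tal_X,\tal_Y)$, with $a\otimes1_Z:=a$ and
$1_Z\otimes a:=\tal_Z(a)$.
Then $\Inv(\alpha):=(\sI^\alpha,\theta)$ is a modular system.
Indeed, (M1) and (M2) are clear.
For (M3), let $y\in\tM$ have finite trace. Lemma \ref{lem:trace} gives
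\[
d(X)\Tr(y\phi_X(ba))=\Tr(\tal_X(y)ba)=\Tr(\tal_Y(y)ab)
=d(Y)\Tr(y\phi_Y(ab)).
\]

\begin{thm}\label{thm:injective}
Let $\sC$ be amenable, and let $\alpha$ and $\beta$ be actions of $\sC$ on
injective factors $M$ and $M_1$ of type II$_\infty$ or III.
\begin{enumerate}
\item They are cocycle conjugate if and only if
$\Inv(\alpha)\cong\Inv(\beta)$.
\item If $M=M_1$, they are strongly cocycle conjugate if and only if there is
an isomorphism $\Inv(\alpha)\to\Inv(\beta)$ that is the identity on $Z(\tM)$.
\end{enumerate}
\end{thm}

For the rest of this section $M$ is such a factor, and $\cZ:=Z(\tM)$.
We need the following theorem of Masuda and Tomatsu
\cite[Theorems 3.15 and 4.12]{MT-app}.
For $\rho\in\End(M)$ of finite index, $\rho(\psi)$ is defined with the
standard left inverse.

\begin{thm}[Masuda--Tomatsu]\label{thm:MT}
Let $\rho\in\End(M)$ have finite index.
\begin{enumerate}
\item If $\widetilde\rho=\id$ on $\cZ$, then there are finitely many
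sequences of partial isometries $(v_i^n)_n$ in $M$ such that
$\sum_iv_i^nv_i^{n*}=1$ and
$\|v_i^n\psi-d(\rho)\rho(\psi)v_i^n\|\to0$ for all $\psi\in M_*$.
\item $\rho$ is centrally trivial if and only if it is \emph{modular}, that
is, there are finitely many isometries $V_i\in(\id,\widetilde\rho)$ with
$\sum_iV_iV_i^*=1$.
\end{enumerate}
\end{thm}

The inclusion $M\subset\tM$ induces a normal embedding
$M^\omega\subset\tM^\omega$ \cite[Section 1.4]{MT-Kac}.
Products of elements of $M^\omega$ and of $\tM$ will be taken in
$\tM^\omega$.
An element of $(\widetilde\rho,\widetilde\sigma)$ intertwines $\rho$ and
$\sigma$ on $M^\omega$, since it does so termwise.
In the other direction, for $v\in M^\omega$ we have
\begin{equation}\label{eq:core}
d(\rho)v\rho(\psi)=d(\sigma)\sigma(\psi)v\ \ (\psi\in M_*)
\quad\Longrightarrow\quad
v\widetilde\rho(y)=\widetilde\sigma(y)v\ \ (y\in\tM).
\end{equation}
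The conclusion is clear for $y\in M$, so consider $y=h_\psi^{it}$.
The element $v\otimes e_{21}$ lies in the centralizer of the ultraproduct of
$d(\rho)\rho(\psi)\oplus d(\sigma)\sigma(\psi)$.
The modular group of an ultraproduct functional acts termwise
\cite[Theorem 4.1]{AH}, and this gives the conclusion.
In particular, $M_\omega$ commutes with $\tM$.

\subsection{From the invariant to an approximate equivalence}
Here $\alpha$ and $\beta$ are \emph{free} actions on $M$, and
$\Phi\colon\Inv(\alpha)\to\Inv(\beta)$ is an isomorphism that is the identity
on $\cZ$.
We write $\sI$ for $\sI^\alpha$.
By Theorem \ref{thm:MT} (2), $\alpha$ and $\beta$ have the same subcategory
$\sC_0$ of centrally trivial objects.
Both are centrally free modulo $\sC_0$, by Lemma \ref{lem:basic}.

If $Y\notin\sC_0$ is simple, then $\sI(\btr,Y)=0$.
Indeed, let $q$ be the join of the range projections of the elements of
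$\sI(\btr,Y)$.
It is $\theta$-invariant and commutes with $\alpha_Y(M)$, so it is $0$ or $1$.
Moreover $(\alpha_Y(x)-x)q=0$ for $x\in M_\omega$, so $q=0$.
By Frobenius reciprocity, for simple $X$ and $X'$ the space $\sI(X,X')$
vanishes unless $X'\prec XN$ for some $N\in\sC_0$.

\begin{lem}\label{lem:kappa}
Let $X$ be simple.
There are an irreducible $\kappa\in\End(M)$ of finite index and a non-zero
$S\in(\kappa\alpha_X,\beta_X)$ such that
\[
S\tka(a)=\Phi(a)S\quad\text{for all }a\in\sI(X,X),
\qquad\text{and}\qquad\tka=\id\text{ on }\cZ.
\]
\end{lem}
\begin{proof}
Put $\mathcal H:=\sI(\btr,\ovl XX)$ and $P:=(P^o_{\ovl XX})^\alpha$.
By the preceding remarks, $\mathcal H$ contains finitely many isometries
$W_i$ with $\sum_iW_iW_i^*=P$, and every $W\in\mathcal H$ equals
$\sum_iW_i(W_i^*W)$, where $W_i^*W\in\cZ$.
In particular $P$ is the join of the ranges of the elements of $\mathcal H$,
so it commutes with $\sI(\ovl XX,\ovl XX)$.

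Let $\nu\colon\mathcal H\to\sI(X,X)$ be the inverse of the Frobenius
bijection $a\mapsto\tal_{\ovl X}(a)R_X^\alpha$.
It commutes with $\theta$, and
\[
\nu(\tal_{\ovl X}(a)Wz)=a\,\nu(W)\,\tal_X(z)
\quad\text{for }a\in\sI(X,X),\ z\in\cZ.
\]
Define
\[
S_0:=\sum_i\Phi(\nu(W_i))\,\tbe_X(W_i^*)
\in(\tbe_X\tal_{\ovl X}\tal_X,\tbe_X).
\]
Since $\Phi(\tal_X(z))=\tbe_X(z)$, we have
\[
S_0\tbe_X(W)=\Phi(\nu(W))\quad(W\in\mathcal H),\qquad S_0=S_0\beta_X(P).
\]
These two equalities determine $S_0$.
So $S_0$ is non-zero and $\theta$-invariant, and thus it lies in $M$.
Put $\rho:=\beta_X\alpha_{\ovl X}$.
For $a\in\sI(X,X)$ we have $S_0\widetilde\rho(a)=\Phi(a)S_0$, because both
sides are supported on $\beta_X(P)$ and send $\tbe_X(W)$ to
$\Phi(a\nu(W))$.
Choose an irreducible $\kappa$ and an isometry $t\in(\kappa,\rho)$ with
$S:=S_0t\ne0$. Then $S\tka(a)=\Phi(a)S$.

Now take $a=z\otimes1_X$ with $z\in\cZ$. This gives $S(\tka(z)-z)=0$.
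The elements $y\in\tM$ with $y(\tka(z)-z)=0$ for all $z\in\cZ$ form a
non-zero left ideal $\tM q$.
It is stable under $\theta$ and under right multiplication by $\kappa(M)$.
Hence $q\in\kappa(M)'\cap M=\C$, and $q=1$.
\end{proof}

\begin{lem}\label{lem:unitary}
For each simple $X$ there is a unitary $u\in M^\omega$ such that
\begin{equation}\label{eq:uX}
u\alpha_X(\psi)=\beta_X(\psi)u\quad(\psi\in M_*),\qquad
ua=\Phi(a)u\quad(a\in\sI(X,X)).
\end{equation}
\end{lem}
\begin{proof}
Let $\cF$ be the von Neumann algebra of those elements of
$M^\omega\otimes M_2(\C)$ that commute with all
$\alpha_X(\psi)\oplus\beta_X(\psi)$ and with all $a\oplus\Phi(a)$.
Fix a faithful state $\varphi\in M_*$, and put $\chi_1:=\alpha_X(\varphi)$
and $\chi_2:=\beta_X(\varphi)$.
Then $\chi_1\oplus\chi_2$ is a faithful normal trace on $\cF$.
We must show that $e_{11}$ and $e_{22}$ are equivalent in $\cF$.
As in \cite[Proposition 2.6]{To}, it suffices to prove that
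$\chi_1(z_1)=\chi_2(z_2)$ for each central element $z_1\oplus z_2$ of $\cF$.

Take $\kappa$ and $S$ from Lemma \ref{lem:kappa}, and $v_i^n$ from
Theorem \ref{thm:MT} (1) for $\kappa$.
We have $\sum_iSv_i^nv_i^{n*}S^*=SS^*\ne0$.
So, after fixing $i$ and passing to a subsequence, $x_n:=Sv_i^n$ satisfies
$x_n^*x_n\to c_1$ and $x_nx_n^*\to c_2\neq0$ in the $\sigma$-weak topology.

For any sequence $k(n)\to\infty$, the element $x:=(x_{k(n)})^\omega$
satisfies \eqref{eq:uX}.
The first relation follows from $S\in(\kappa\alpha_X,\beta_X)$, from
\eqref{eq:Tpsi} in the category $\End(M)$, and from
$d(\alpha_X)=d(\beta_X)$.
The second follows from \eqref{eq:core} and Lemma \ref{lem:kappa}.
Thus $x\otimes e_{21}\in\cF$.
By freeness, $c_1=\tau(x^*x)$ and $c_2=\tau(xx^*)$ are scalars.
They are equal by the trace property.

Represent $z_1$ and $z_2$ by sequences, and choose $k(n)$ growing so fast
that $\chi_1(z_1x^*x)=c_1\chi_1(z_1)$ and $\chi_2(z_2xx^*)=c_2\chi_2(z_2)$.
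Since $xz_1=z_2x$, the two left sides are equal.
Hence $\chi_1(z_1)=\chi_2(z_2)$.
\end{proof}

\begin{lem}\label{lem:bimodular}
There is a $\sC_0$-bimodular approximate equivalence from $\alpha$ to
$\beta$.
\end{lem}
\begin{proof}
For $N\in\sC_0$, take isometries $V_i\in\sI(\btr,N)$ with
$\sum_iV_iV_i^*=1$, and put $w_N:=\sum_i\Phi(V_i)V_i^*$.
This unitary satisfies $w_NV=\Phi(V)$ for all $V\in\sI(\btr,N)$.
So it does not depend on the $V_i$, and it is $\theta$-invariant.
Thus $w_N\in(\alpha_N,\beta_N)\subset M$.

Let $\cX\subset\Irr(\sC)$ be a set of representatives, containing $\btr$,
for the equivalence relation ``$X'\prec XN$ for some $N\in\sC_0$''.
For $X\in\cX$ take a unitary $u_X$ as in Lemma \ref{lem:unitary}, with
$u_\btr=1$.
Given an object $Y$, choose finitely many $X_l\in\cX$, $N_l\in\sC_0$ and
$T_l\in\sC(Y,X_lN_l)$ with $\sum_lT_l^*T_l=1_Y$. Put
\[
u_Y:=\sum_lT_l^{\beta*}\,u_{X_l}\alpha_{X_l}(w_{N_l})\,T_l^\alpha
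\in M^\omega.
\]
By \eqref{eq:Tpsi}, $u_Y\alpha_Y(\psi)=\beta_Y(\psi)u_Y$.

Let $V_{li}$ be the isometries chosen for $N_l$, and put
$a_{li}:=T_l^{\alpha*}\tal_{X_l}(V_{li})\in\sI(X_l,Y)$.
Then $\sum a_{li}a_{li}^*=1$, and \eqref{eq:core} gives
\begin{equation}\label{eq:uY}
u_Y=\sum_{l,i}\Phi(a_{li})\,u_{X_l}\,a_{li}^*.
\end{equation}
Let $X\in\cX$ and $a\in\sI(X,Y)$.
Then $a_{li}^*a=0$ unless $X_l=X$, so \eqref{eq:uX} and \eqref{eq:uY} give
$u_Ya=\Phi(a)u_X$.
This has several consequences.
The definition of $u_Y$ agrees with the earlier one when $Y\in\cX$.
We have $u_N=w_N\in M$ for $N\in\sC_0$.
Each $u_Y$ is a unitary, by \eqref{eq:uY}.
Finally,
\[
u_{Y'}b=\Phi(b)u_Y\quad\text{for all }b\in\sI(Y,Y'),
\]
as one sees by multiplying both sides by $a_{li}$ on the right.
In particular $u$ is an approximate equivalence.

Let $N\in\sC_0$, with isometries $V_i$ as above.
Applying the last equality to $V_i\otimes1_Y$ and to $1_Y\otimes V_i$, we
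obtain
\begin{align*}
u_{NY}&=\sum_i\Phi(V_i)u_YV_i^*=u_N\sum_iV_iu_YV_i^*=u_N\alpha_N(u_Y),\\
u_{YN}&=\sum_i\tbe_Y(\Phi(V_i))\,u_Y\,\tal_Y(V_i^*)=u_Y\alpha_Y(u_N).
\end{align*}
The last step uses \eqref{eq:core}.
\end{proof}

\subsection{Completeness of the invariant}\label{subsect:complete}

\begin{proof}[Proof of Theorem \ref{thm:injective}]
If $\beta=(\vartheta\cdot\alpha)^v$, then
$a\mapsto v_Y\widetilde\vartheta(a)v_X^*$, $a\in\sI^\alpha(X,Y)$, is an
isomorphism of the invariants.
If $\vartheta$ is approximately inner, then $\widetilde\vartheta=\id$ on
$\cZ$ by the continuity of the Connes--Takesaki module.
This proves the ``only if'' parts.

(2). Let $\Phi$ be an isomorphism that is the identity on $\cZ$.
For free actions, the assertion follows from Lemma \ref{lem:bimodular} and
Theorem \ref{thm:criterion}.

In general, let $\sC'$ be the category with the objects of $\sC$ and the
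morphism spaces $(\alpha_X,\alpha_Y)=\sI^\alpha(X,Y)^\theta$, completed with
respect to direct sums and subobjects.
It has at most countably many simple objects.
Enlarging the morphism spaces can only increase $\|X\|$ and decrease $d(X)$.
So $\|X\|=d(X)$ still holds in $\sC'$ for $X\in\sC$.
It then holds for all subobjects, since $\|\cdot\|$ is subadditive and $d$ is
additive. Thus $\sC'$ is amenable.

The endomorphisms of an infinite factor have direct sums and subobjects.
So $\alpha$ extends to a free action of $\sC'$, and by means of $\Phi$ so
does $\beta$.
Cutting down by the isometries that define the new objects, we extend $\Phi$
to an isomorphism between the invariants of the extended actions.
By the free case these actions are strongly cocycle conjugate, and hence so
are their restrictions to $\sC$.

(1). An isomorphism $\Phi$ restricts to an isomorphism between the flows of
weights of $M$ and $M_1$.
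By the classification of injective factors \cite{Co,Kr,Ha} and the
surjectivity of the Connes--Takesaki module \cite{ST}, this restriction is
induced by an isomorphism $\vartheta\colon M\to M_1$.
Apply (2) to $\vartheta\cdot\alpha$ and $\beta$.
\end{proof}

\section{Model actions}

\begin{thm}\label{thm:model}
Let $\sC$ be amenable.
Every modular system $(\sI,\theta)$ over $\sC$ is isomorphic to
$\Inv(\alpha)$ for an action $\alpha$ on an injective factor of type
II$_\infty$ or III.
\end{thm}

We first realize $\sI$ on an injective von Neumann algebra, and then pass to
a core in order to make the flow scale a trace.

\subsection{An inductive limit}
The partial traces $E_W$ make sense in $\sI$.
They are faithful normal conditional expectations, and they commute with
$\theta$ and with tensoring on the left.

Each algebra $\sI(Y,Y)$ is of type I.
Indeed, the conjugate equations give
$a=d(Y)(1_Y\otimes R_Y^*)(b\otimes1_Y)$ with
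$b:=(a\otimes1_{\ovl Y})\ovl R_Y$.
Hence $a^*a\le d(Y)^2E_Y(a^*a)\otimes1_Y$, and the right side is central in
$\sI(Y,Y)$.
So $d(Y)^2E_Y(e)\otimes1_Y$ dominates the central support of any projection
$e$.
Therefore at most $d(Y)^2$ non-zero projections can be orthogonal and
mutually equivalent.

We now choose objects $H_n=X_1\cdots X_n$ inductively, with $H_0=\btr$.
Apply Lemma \ref{lem:Folner} with trivial $\sC_0$, with $\delta=1/n$, and
with a self-conjugate object that contains $\btr$ and $H_{n-1}$.
This gives $K_n\subset\Irr(\sC)$.
Let $X_n$ contain $\btr$ and the first $n$ simple objects in a fixed
enumeration.
Choose its multiplicities so that the probability measure
\[
\mu_n(W):=d(W)\dim\sC(W,X_n)/d(X_n)
\]
is within $1/n$ in $\ell^1$ of the normalized restriction of $m=d^2$ to
$\ovl{K_n}$.

Let $A(Y,Y')$ be the W$^*$-inductive limit of the spaces $\sI(YH_n,Y'H_n)$,
taken with respect to the embeddings $a\mapsto a\otimes1_{X_{n+1}}$ and the
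expectations $E_{X_{n+1}}$.
Its elements $t$ correspond to the bounded sequences
$t_n\in\sI(YH_n,Y'H_n)$ with $E_{X_n}(t_n)=t_{n-1}$, and $t_n\to t$
$\sigma$-weakly.
These spaces form a W$^*$-category that contains $\sI$, and the algebras
$A(Y,Y)$ are injective.
The flow $\theta$ and the functors $1_Y\otimes\,\cdot\,$ commute with the
expectations, so they extend normally to $A$.
The extended flow is continuous.
The same construction applied to $\sC$ gives a subcategory
$A_\sC\subset A$, on which $\theta$ is trivial.

\begin{lem}\label{lem:commutant}
An element $t\in A(Y,Y')$ satisfies
$t(1_Y\otimes x)=(1_{Y'}\otimes x)t$ for all $x\in A(\btr,\btr)$
if and only if $t\in\sI(Y,Y')$.
\end{lem}
\begin{proof}
The ``if'' part is clear.
For the converse, Frobenius reciprocity lets us assume that
$t\in A(\btr,Y)$. Let $\|t\|\le1$ and fix $n$.
Then $t_n$ intertwines the actions of $\sC(H_n,H_n)$.
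Hence there are contractions $\eta_V\in\sI(V,YV)$, $V\in\Irr(\sC)$, such that
the natural family
\[
\eta_Z:=\sum_V\sum_{T\in\ONB(V,Z)}(1_Y\otimes T)\eta_VT^*
\]
has $\eta_{H_n}=t_n$.
With $H:=H_{n-1}$ and $K:=K_n$, we get
\begin{equation}\label{eq:martingale}
t_{n-1}=\sum_W\mu_n(W)E_W(\eta_{HW}).
\end{equation}
We claim that
\begin{equation}\label{eq:mean}
\sum_{W\in\ovl K}d(W)^2E_W(\eta_{HW})
=\sum_{V}d(V)^2(1_Y\otimes\ovl R_V^*\otimes1_H)
(\eta_V\otimes P^K_{\ovl VH})(\ovl R_V\otimes1_H).
\end{equation}
Both sides are natural in $H$, so in proving this we may replace $H$ by a
simple object.
The equation
\[
d(W)(T^*\otimes1_{\ovl W})(1_H\otimes\ovl R_W)
=d(V)(1_V\otimes U^*)(\ovl R_V\otimes1_H)
\]
defines a linear bijection $T\mapsto U$ from $\sC(V,HW)$ onto
$\sC(\ovl W,\ovl VH)$.
It is unitary, since for isometries $T$ and $U$ both sides have squared norm
$d(V)d(W)/d(H)$.
This equation turns $d(W)^2E_W((1_Y\otimes T)\eta_VT^*)$ into
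\[
d(V)^2(1_Y\otimes\ovl R_V^*\otimes1_H)(\eta_V\otimes UU^*)
(\ovl R_V\otimes1_H).
\]
Summing over $T$, $V$ and $W$ proves \eqref{eq:mean}.

On the right of \eqref{eq:mean}, the term indexed by $V$ has norm at most
$d(V)^2$.
It equals $d(V)^2E_V(\eta_V)\otimes1_H$ if $\ovl V\in K^-$, and it vanishes
if $\ovl V\notin K^+$.
Comparing with \eqref{eq:martingale}, we find that $t_{n-1}$ is within $2/n$
in norm of the unit ball of $\sI(\btr,Y)$.
That ball is $\sigma$-weakly compact, so it contains $t$.
\end{proof}

Each $A_\sC(Y,Y)$ is a factor.
Indeed, the lemma with $\sI=\sC$ shows that a central projection $z$ lies in
$\sC(Y,Y)$.
If $z\ne0,1$, then for large $n$ the subobjects of $YH_n$ given by $z$ and by
$1-z$ both contain $\btr$, which contradicts centrality.
Applying this to $\btr\oplus s$ for $s\in\cS$, we find unitaries
$w_s\in A_\sC(s,\btr)\mathbin{\bar\otimes}B(\ell^2)$.
Extend them to words by $w_{XY}:=w_X(1_X\otimes w_Y)$.

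Put $B:=A(\btr,\btr)\mathbin{\bar\otimes}B(\ell^2)$ and
\[
\gamma_X(x):=w_X(1_X\otimes x)w_X^*\quad(x\in B).
\]
Identify $a\in\sI(X,Y)$ with $w_Yaw_X^*\in B$.
Under this identification $a\otimes1_Z=a$ and $1_Z\otimes a=\gamma_Z(a)$.
So $\gamma$ is an action of $\sC$ on the injective algebra $B$, and
Lemma \ref{lem:commutant} shows that
\begin{equation}\label{eq:realize}
(\gamma_X,\gamma_Y)=\sI(X,Y).
\end{equation}
Let $\vartheta$ be the flow on $B$ induced by $\theta$.
Since the $w_X$ are fixed, $\vartheta$ commutes with $\gamma$ and restricts
to $\theta$ on $\sI$.

\subsection{Passing to the core}

\begin{proof}[Proof of Theorem \ref{thm:model}]
Let $R_\infty$ be the injective factor of type III$_1$.
Extend $\gamma$ and $\vartheta$ to $B_1:=B\mathbin{\bar\otimes}R_\infty$ by
the identity on $R_\infty$.
Let $\cN$ be the core of $B_1$, with dual flow $\theta^1$.
We claim that
\begin{equation}\label{eq:realize2}
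(\tga_X,\tga_Y)=\sI(X,Y)\quad\text{in }\cN.
\end{equation}

The algebra $\cN$ sits in
$\widetilde B\mathbin{\bar\otimes}\widetilde R_\infty$, where it is fixed by
the automorphisms $\theta^B_t\otimes\theta^{R_\infty}_{-t}$.
The relative commutant theorem \cite{CT} gives
$R_\infty'\cap\widetilde R_\infty=\C$.
Hence $R_\infty'\cap\cN=B$.
An element of $(\tga_X,\tga_Y)$ commutes with $R_\infty$, so it lies in $B$,
and thus in $\sI(X,Y)$ by \eqref{eq:realize}.

Conversely, let $a\in\sI(X,Y)$.
By Frobenius reciprocity, $\gamma_{\ovl X}(a)R_X=a'R_Y$ for some
$a'\in\sI(\ovl Y,\ovl X)$.
Hence there is $r\in\sI(\btr,\ovl YX)$ such that
\[
d(X)\phi_X(xa)-d(Y)\phi_Y(ax)=r^*\gamma_{\ovl Y}(x)R_Y
\quad\text{for all }x\in B_1.
\]
Write $r=\gamma_{\ovl Y}(b)R_Y$ with $b\in\sI(Y,X)$, and take $x=b$.
Then (M3) gives $r^*r=0$.
So $d(X)a\gamma_X(\psi)=d(Y)\gamma_Y(\psi)a$ for all $\psi$, and $a$
intertwines $\tga_X(h_\psi^{it})$ with $\tga_Y(h_\psi^{it})$.
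This proves \eqref{eq:realize2}.

The canonical extension $\widetilde\vartheta$ is a flow on $\cN$ that
preserves $\Tr$ and commutes with $\theta^1$ and $\tga$.
Therefore $\theta'_t:=\theta_t^1\circ\widetilde\vartheta_t$ is a flow that
scales $\Tr$ by $e^{-t}$, commutes with $\tga$, and restricts to $\theta_t$
on $\sI$.
So $(\cN,\theta')$ is the core of $M:=\cN^{\theta'}$.
By \eqref{eq:realize2}, $Z(\cN)=\sI(\btr,\btr)$, and $M$ is a factor by (M2).
It is injective because $\cN$ is, and it is infinite because it contains
$R_\infty$.
It is not of type I, because $\cN$ is the core of a type III algebra.

Let $\alpha$ be the restriction of $\tga$ to $M$.
Lemma \ref{lem:trace}, applied first to $B_1$ and then to $M$, shows that
$\tal=\tga$.
Thus $\Inv(\alpha)\cong(\sI,\theta)$ by \eqref{eq:realize2}.
\end{proof}

\section{Classification of amenable subfactors}

Let $N\subset M$ be an inclusion of infinite factors with finite index, and
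let $\iota$ be the inclusion map.
Fix a conjugate $\ovl\iota\colon M\to N$ and a standard solution
$(R_\iota,\ovl R_\iota)$.
The associated \emph{Q-system} consists of
\[
\gamma:=\ovl\iota\iota\in\End(N),\qquad w:=R_\iota\in(\id,\gamma),\qquad
x:=\ovl\iota(\ovl R_\iota)\in(\gamma,\gamma^2).
\]
The standard invariant is amenable exactly when $\gamma$ generates an
amenable category.

Let $\sI(N\subset M)$ be the W$^*$-tensor category with objects
$0,1,2,\dots$ and morphism spaces
$(\tga^k,\tga^l)\subset\widetilde N$, equipped with the dual flow and with
the two morphisms $w$ and $x$.
The algebras $(\tga^k,\tga^k)$ are higher relative commutants of the
inclusion of the cores.
An isomorphism between two such structures is a strict tensor $*$-isomorphism
that fixes the objects and preserves the flow, $w$ and $x$.

\begin{thm}\label{thm:subfactor}
Let $N\subset M$ and $N_1\subset M_1$ be inclusions of injective factors of
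type II$_\infty$ or III, with finite index and amenable standard invariants.
They are isomorphic if and only if
$\sI(N\subset M)\cong\sI(N_1\subset M_1)$.
\end{thm}
\begin{proof}
The Q-system is unique up to unitary equivalence, so the condition is
necessary.

Conversely, let $\Phi$ be an isomorphism, and let $(\gamma_1,w_1,x_1)$ be the
Q-system of the second inclusion.
Let $\sC$ be the completion of the category with morphism spaces
$(\gamma^k,\gamma^l)$ with respect to direct sums and subobjects.
It is amenable.
As in Section \ref{subsect:complete}, it acts on $N$ tautologically and on
$N_1$ through $\Phi$, and $\Phi$ extends to an isomorphism between the
invariants of these two actions.
By Theorem \ref{thm:injective} they are cocycle conjugate.
Hence there are an isomorphism $\vartheta\colon N\to N_1$ and a unitary
$v\in N_1$ such that
\[
\gamma_1=\Ad v\circ\vartheta\gamma\vartheta^{-1},\qquad
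w_1=v\vartheta(w),\qquad x_1=\gamma_1(v)v\,\vartheta(x)\,v^*.
\]
So $\vartheta$ carries the first Q-system to one that is unitarily equivalent
to the second.
A Q-system determines its extension \cite{Lo,BKLR}, and therefore $\vartheta$
extends to an isomorphism from $M$ onto $M_1$.
\end{proof}

\end{document}
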